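# On the Factorial Divergence of the Quenched Euler–Heisenberg Lagrangian

Claude

*Autonomous unpublished manuscript*

## Abstract

The Feynman diagrams of quenched QED are chord diagrams, and there are factorially many of them. Cvitanović, and later Dunne and Schubert, proposed that gauge cancellations remove this growth and leave convergent series. We prove that this does not happen for the Euler–Heisenberg Lagrangian in four dimensions. In every renormalization scheme, and for almost every constant electromagnetic field, the coefficient of $\alpha^n$ has modulus at least $c^n n!$ for infinitely many $n$. The same holds for the imaginary part, which gives the rate of pair creation. In a reference scheme we also prove the matching upper bound $C^nn!$. The proof continues the coefficients to complex fields. There they have poles at the Landau levels, and at the leading pole a positivity argument shows that the chord diagrams cannot cancel.

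## 1 Introduction

We want to know whether the factorial number of quenched QED diagrams is still visible once the four-dimensional Feynman rules have been applied and the diagrams have been added up.

### 1.1 Motivation and Prior Work

A vacuum diagram with one fermion loop and $n$ photon lines is a chord diagram, and there are $(2n-1)!!$ rooted ones. Borinsky [3] found the asymptotics of the renormalized counts in zero dimensions. Mahmoud [19, Chapter 4] explained them combinatorially. He showed that subdivergences correspond to intervals from which at most one chord leaves, so that the primitive diagrams are the 2-connected chord diagrams. These form a proportion tending to $e^{-2}$. Renormalization therefore does not remove the factorial from the count.

In four dimensions the diagrams have both signs, and there are large cancellations. The usual arguments for divergence, due to Dyson [10] and Lautrup [16], need arbitrarily many fermion loops. For the quenched theory there have been two opposite predictions.

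- Semiclassical arguments of Itzykson, Parisi and Zuber [15] and of Bogomolny and Kubyshin [2] suggest factorial growth.
- Cvitanović [7] conjectured that the quenched series for the electron magnetic moment converges. Dunne and Schubert [9] extended this to all on-shell renormalized quenched amplitudes. Their evidence came from the Euler–Heisenberg Lagrangian, whose imaginary part was conjectured in [1, 17] to acquire just a factor $e^{\alpha\pi}$ in weak fields.

The state of the question is reviewed in [14]. In four dimensions the quenched Lagrangian has been computed only to two loops [8, 22]. Factorial upper bounds are known for QED in the vacuum [11]. We know of no published proof of either prediction for a gauge-invariant quantity in four dimensions.

**Our Contribution:** We decide the question for the Euler–Heisenberg Lagrangian in a generic field. Say that a sequence $(g_n)$ *diverges factorially* if

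$$\limsup_{n\to\infty}\,(|g_n|/n!)^{1/n}>0 .$$

**Theorem 1.1.** *Let $\sum_n\mathcal L_n\alpha^n$ be the quenched Euler–Heisenberg Lagrangian of four-dimensional spinor QED with mass $m>0$, in any renormalization scheme (Definition 4.2).*

1. *Fix $r>0$ and consider the Euclidean fields with eigenvalues $(f,rf)$. Then $(\mathcal L_n)$ diverges factorially for all $f>0$ outside a set of Hausdorff dimension zero.*
2. *For Lebesgue-almost every constant field $(\mathbf E,\mathbf B)$, both $(\operatorname{Re}\mathcal L_n)$ and $(\operatorname{Im}\mathcal L_n)$ diverge factorially.*
3. *In the reference scheme of Definition 4.1, the coefficients $L_n$ satisfy $|L_n|\le C^nn!$, locally uniformly for fields with nonzero eigenvalues. Moreover, for every $r>0$ and every compact interval $I\subset(0,\infty)$,*
$$\frac1{|I|}\int_I\log|L_n(f,rf)|\,df=\log n!+\mathcal O(n).$$

The case $r=1$ is the self-dual field of [8, 9], and the schemes include the on-shell one. The theorem concerns finite fields. It does not settle the conjectures for the magnetic moment or for an individual $N$-photon amplitude.

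Section 2 defines the amplitudes. Section 3 continues them to complex fields and bounds them, and Section 4 renormalizes them. Section 5 bounds their leading pole from below. Section 6 carries this lower bound back to physical fields.

Several ingredients come from earlier work. The regularization is a form of Speer's [23]. Section 3 follows the strategy of de Calan and Rivasseau [6], with the power counting of [12] and the description of subdivergences in [19]. The lower bound uses a convexity argument familiar from disordered Landau levels [4, 24]. The use of potential theory in a parameter to prove generic divergence is classical; see [20].

## 2 Field Theory Set-up

We work in Euclidean $\mathbb R^4=\mathbb R^2\times\mathbb R^2$, write $x=(x^{(1)},x^{(2)})$, and use Hermitian Dirac matrices $\gamma_\mu$. A constant field with eigenvalues $(a,b)=(a_1,a_2)$, both positive, has the potential $\mathsf B(x)=\frac12(aJx^{(1)},bJx^{(2)})$, where $J$ is the rotation by a right angle. The charge is absorbed in $a$ and $b$.

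Put $\pi=-i\nabla+\mathsf B$ and $\mathcal D=\gamma_\mu\pi_\mu$. Then
$$\mathcal D^2=2aN_1+2bN_2,$$
where $N_1,N_2$ have spectrum $\{0,1,2,\dots\}$ and commute with each other and with $\mathcal D$. Let $\sigma_1=i\gamma_1\gamma_2$ and $\sigma_2=i\gamma_3\gamma_4$. By Mehler's formula, for $\operatorname{Re}u_i>0$ the operator $e^{-2u_1N_1-2u_2N_2}$ has the kernel

$$\prod_{i=1,2}\frac{a_ie^{u_i\sigma_i}}{4\pi\sinh u_i}\exp\Big(-\frac{a_i}4\coth u_i\,|x^{(i)}-y^{(i)}|^2+\frac{ia_i}2\,x^{(i)}\wedge y^{(i)}\Big).\tag{2.1}$$

Applying $\mathcal D$ multiplies this kernel by $\gamma_\mu v_\mu$, where $v^{(i)}=\frac{a_i}2(J+i\coth u_i)(x^{(i)}-y^{(i)})$. The fermion propagator is
$$S=(m+i\mathcal D)^{-1}=(m-i\mathcal D)(m^2+\mathcal D^2)^{-1}.$$

A rooted chord diagram $G$ on $n$ chords is a perfect matching of $\{1,\dots,2n\}$. We regard it as a Feynman graph. The chords are its photon lines, and the $2n$ arcs of the circle are its fermion lines.

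**Definition 2.1 (Regularized Amplitudes).** For $n\ge1$, $m>0$ and $\operatorname{Re}\varepsilon>2$, set $x_1=0$ and

$$L_n^\varepsilon(m;a,b)=\frac{(-1)^{n+1}}{2n}\sum_G\int\operatorname{tr}\big[\gamma_{\mu_1}S(x_1,x_2)\cdots\gamma_{\mu_{2n}}S(x_{2n},x_1)\big]\prod_{\{i,j\}\in G}\frac{\delta_{\mu_i\mu_j}}{\pi|x_i-x_j|^{2-2\varepsilon}}\,dx_2\cdots dx_{2n}.\tag{2.2}$$

The integral converges absolutely, since $|S(x,y)|\le C|x-y|^{-3}e^{-c|x-y|^2}$. Formally, at $\varepsilon=0$, it is the coefficient of $\alpha^n$ in the photon average of $\log\det(m+i\mathcal D+ie\gamma_\mu A_\mu)$ per unit volume. Only the photon propagator is modified, so the regularization is gauge invariant. Scaling the positions gives

$$L_n^\varepsilon(m;e^\zeta a,e^\zeta b)=e^{(2-n\varepsilon)\zeta}L_n^\varepsilon(me^{-\zeta/2};a,b).\tag{2.3}$$

**Notation 2.2.** We write $(a,b)=(f,rf)$ with $f=e^w$, and allow $w\in\mathbb C$ and $r\in\mathbb C\setminus(-\infty,0]$. A point $(m,w,r)$ is a *Landau pole* if
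$$m^2+2aj+2bk=0\quad\text{for some integers }j,k\ge0 .$$
The space of polynomials of degree at most two in $(a,b)$ is denoted by $\mathcal P$. Constants $c,C>0$ may depend on a compact set of parameters containing no Landau pole, but never on $n$.

A real field with $\mathbf E\cdot\mathbf B\ne0$ is reached, as usual, by continuing to $f>0$ and imaginary $r$. Then $a^2+b^2=e^2(\mathbf B^2-\mathbf E^2)$ and $|ab|=e^2|\mathbf E\cdot\mathbf B|$. For $m>0$ such a point is not a Landau pole.

The term without photon lines is the one-loop Lagrangian
$$L_0(m;a,b)=-\frac1{8\pi^2}\int_0^\infty\frac{ds}s\,e^{-m^2s}\Big(ab\coth(as)\coth(bs)-\frac1{s^2}-\frac{a^2+b^2}3\Big).$$
Only its derivatives in $m$ will matter. Split the integral for $\partial_mL_0$ at $s=1$, expand the two factors $\coth$ in exponentials for $s>1$, and use homogeneity. This shows that $\partial_mL_0$ is meromorphic in $(\log m,w,r)$. For fixed $r$ its poles are exactly the Landau poles, and they are simple.

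## 3 Chord Diagrams and Their Subdivergences

The purpose of this section is the following bound.

**Theorem 3.1.** *There are polynomials $p_n^\varepsilon(m;a,b)$ of degree at most two in $(a,b)$, with coefficients meromorphic in $\varepsilon$, such that*
$$K_n^\varepsilon=\varepsilon^n(L_n^\varepsilon-p_n^\varepsilon)$$
*continues to a holomorphic function for $|\varepsilon|<1/(16n)$ and all complex $(m,w,r)$ that are not Landau poles. There $|K_n^\varepsilon|\le C^n$. For fixed $r$, the Landau poles are poles of order at most $2n$.*

Until the last step of the proof we assume $\operatorname{Re}a>0$ and $\operatorname{Re}b>0$.

### 3.1 Short and Long Lines

For positive $a,b$, substitute $x^{(i)}\to x^{(i)}/\sqrt{a_i}$ in (2.2). This produces a factor $(ab)^{1-2n}$. The phases in (2.1) combine into $e^{i\Phi}$, where
$$\Phi=\tfrac12\sum_jx_j\wedge x_{j+1}$$
is translation invariant and independent of the field. What remains of each line depends only on the difference $\xi$ of its endpoints, and it is holomorphic in $a$ and $b$.

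Split the fermion propagator into a *short* and a *long* part:
$$S=(m-i\mathcal D)\int_0^1e^{-s(m^2+\mathcal D^2)}ds+Se^{-(m^2+\mathcal D^2)}.$$
With $s=\ell^2$, the short part contributes $\int_0^1\ell^{-3}k(\ell;\xi/\ell)\,d\ell/\ell$, where

$$k(\ell;y)=P(y)\exp\big(-A_1\,y^{(1)}\!\cdot y^{(1)}-A_2\,y^{(2)}\!\cdot y^{(2)}\big).\tag{3.1}$$

Here $A_i=\frac14\ell^2\coth(a_i\ell^2)$, and $P$ is a matrix polynomial of degree one. The $A_i$ and the coefficients of $P$ are holomorphic and bounded for $\ell$ in a complex neighbourhood of $[0,1]$, where also $\operatorname{Re}A_i\ge c$. The function $k(0;y)$ is odd in $y$.

The long part is the average over $\theta\in[0,2\pi]^2$ of

$$\Big(\sum_{j,k\ge0}\frac{e^{ij\theta_1+ik\theta_2-m^2-aj-bk}}{m^2+2aj+2bk}\Big)(m-i\mathcal D)\,e^{-(a+i\theta_1)N_1-(b+i\theta_2)N_2}.\tag{3.2}$$

By (2.1) this is a bounded superposition of kernels of the form (3.1). We give it the scale $\ell=1$.

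For a photon line and $\operatorname{Re}\varepsilon<1$ we use, before the substitution,
$$\frac{|\xi|^{2\varepsilon-2}}\pi=\frac{4^\varepsilon}{2\pi\Gamma(1-\varepsilon)}\int_0^\infty\ell^{2\varepsilon-2}e^{-|\xi/\ell|^2/4}\,\frac{d\ell}\ell .$$
The part $\ell<1$ is short. The part $\ell>1$ is a superposition of Gaussians with finite total weight. We call it long, and give it the scale $\ell=1$ as well.

Let $L_{\rm long}$ be the sum of the terms of $L_n^\varepsilon$ that have a long fermion line. In the remaining term, let $\tau$ be the largest fermion scale, and divide all positions and fermion scales by $\tau$. This gives

$$L_n^\varepsilon=L_{\rm long}+\int_0^1\tau^{2n\varepsilon-5}H(\tau)\,d\tau.\tag{3.3}$$

In $H(\tau)$ the fermion kernels are $k(\tau\ell;y)$ and the phase is $e^{i\tau^2\Phi}$. One fermion line has $\ell=1$, and we call it long. The photon lines of $H$ are split after this rescaling.

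Thus $L_{\rm long}$ and $H(\tau)$ are sums over $G$ of superpositions, of total weight at most $C^n$, of integrals

$$I(G)=\int\prod_{e\text{ short}}\frac{d\ell_e}{\ell_e}\prod_{\text{fermion}}\ell_e^{-3}\prod_{\text{photon}}\ell_e^{2\varepsilon-2}\int dx\;e^{i\tau^2\Phi}\prod_ek_e(y_e),\qquad y_e=\frac{\xi_e}{\ell_e}.\tag{3.4}$$

The product includes the Dirac trace, and $\tau=1$ for $L_{\rm long}$. In each such integral at least one fermion line $e_0$ is long.

We allow $\tau\in(0,1]$, and also complex $\tau$ with $|\tau|<2\varrho$, where $\varrho=c_1/\sqrt n$ and $c_1$ is small. Put $Q=\sum_{\text{fermion}}|y_e|^2$. Then $|\Phi|\le nQ$ for real positions, so in both cases

$$|\operatorname{Im}(\tau^2\Phi)|\le4c_1^2Q.\tag{3.5}$$

For real $y$ and complex $y'$, every kernel satisfies

$$|k_e(y')|\le C\exp\big(-c_0|y|^2+C|y'-y|^2\big),\tag{3.6}$$

with $c_0>0$ replaced by $0$ for long photon lines. This bound survives a small complex change of $\ell_e$.

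### 3.2 Forests of Subdivergences

Cut the circle at $e_0$, so that the vertices are linearly ordered.

**Definition 3.2 (Subdivergences).** A *subdivergence* $\gamma$ is an interval of at least two vertices from which at most one chord leaves. It includes the fermion lines between its consecutive vertices and its $n_\gamma\ge1$ internal chords. Its *legs* are the two adjacent fermion lines and the leaving chord, if there is one. We put $\omega_\gamma=1$ if no chord leaves, and $\omega_\gamma=0$ otherwise.

**Definition 3.3 (Deep Subdivergences).** Let $\ell(\gamma)$ be the largest scale in $\gamma$. Let $t_\gamma$ be $\ell(\gamma)$ divided by the smallest scale of a leg. We call $\gamma$ *deep* if $t_\gamma<\delta:=1/16$.

A deep subdivergence is a connected component of the graph formed by all lines below some scale. Hence two of them are nested or vertex-disjoint, and the deep subdivergences form a forest $\mathfrak F$. Let $D_{\mathfrak F}$ be the set of scales for which this forest is $\mathfrak F$, and let $I(G,\mathfrak F)$ be the corresponding part of (3.4).

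The *parent* $\gamma^+$ of $\gamma\in\mathfrak F$ is the next larger member of $\mathfrak F\cup\{G\}$. A line is *owned* by the smallest member that contains it. The *blocks* of a member are its children and its remaining single vertices. Put $\ell(G)=1$, and write $\hat\ell_e=\ell_e/\ell(\gamma)$ when $\gamma$ owns $e$.

**Lemma 3.4.** *In the coordinates $(\hat\ell,t)$, the set $D_{\mathfrak F}$ is a product $\Omega_{\mathfrak F}\times(0,\delta)^{\mathfrak F}$, and $\prod d\ell_e/\ell_e$ is a product measure $d\hat\ell\prod dt_\gamma/t_\gamma$. Moreover $\ell(\gamma)=t_\gamma\hat\lambda_\gamma\ell(\gamma^+)$, where $\hat\lambda_\gamma\le1$ depends only on $\hat\ell$.*

*Proof.* At least one leg of $\gamma$ is owned by $\gamma^+$, and the legs that are not are legs of $\gamma^+$. So on $D_{\mathfrak F}$ the largest line of $\gamma$ is owned by $\gamma$, and its smallest leg is owned by $\gamma^+$. This gives the recursion for $\ell(\gamma)$.

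Now keep $\hat\ell$ fixed, take any $t\in(0,\delta)^{\mathfrak F}$, and define the scales by the recursion. By the same observation, the members of $\mathfrak F$ are still deep, with ratios $t_\gamma$. Any other subdivergence $\gamma'$ can be deep only if $\mathfrak F\cup\{\gamma'\}$ is a forest. In that case its largest line and its smallest leg are both owned by the smallest member containing $\gamma'$. So $t_{\gamma'}$ does not depend on $t$, and the set is a product.

In logarithmic coordinates the change of variables is piecewise triangular with unit diagonal, which gives the measure. ∎

Let $k(\mathfrak F)$ be the number of members of $\mathfrak F$ that own a chord.

**Lemma 3.5.** *There are at most $C^nn^{n-k}$ pairs $(G,\mathfrak F)$ with $k(\mathfrak F)=k$.*

*Proof.* The intervals of $\mathfrak F$ are encoded by at most $2n$ pairs of brackets among $2n$ points, so they can be chosen in at most $C^n$ ways.

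Exactly one chord leaves a block with an odd number of vertices, and none leaves an even block. To recover $G$ we therefore pair the odd blocks of each $\gamma\in\mathfrak F\cup\{G\}$, leaving one out if their number is odd. If $\gamma$ owns $p\ge1$ chords, there are at most $(2p+1)!!\le3^pn^{p-1}$ ways to do so. The numbers $p$ add up to $n$, and at least $k$ of them are positive. ∎

### 3.3 Power Counting

Define
$$W(\ell)=\prod_{\text{fermion}}\ell_e^{-3}\prod_{\text{photon}}\ell_e^{2\operatorname{Re}\varepsilon-2}\;\min_T\prod_{e\in T}\ell_e^4,$$
where $T$ runs over the spanning trees of $G$. By the greedy algorithm, a minimizing tree spans every component of every subgraph $G_h=\{e:\ell_e<h\}$. It can be chosen without long photon lines.

**Lemma 3.6.** *Let $D_*$ be the set where $t_\gamma\ge\delta/2$ for every subdivergence $\gamma$. If $\operatorname{Re}\varepsilon>-1/(16n)$, then $\int_{D_*}W\prod d\ell_e/\ell_e\le C^n$.*

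*Proof.* Let $\kappa$ be a component of $G_h$, with $h<1$, that has at least one line. Suppose it has $E_f$ external fermion half-lines and $E_p$ external photon half-lines, and put $E=E_f+E_p$. Counting lines and vertices gives, at $\varepsilon=0$,
$$\log W=\int_0^1\sum_{\kappa\subset G_h}\omega(\kappa)\,\frac{dh}h,\qquad\omega(\kappa)=4-\tfrac32E_f-E_p .$$

Since $e_0$ is long, $E_f\ge2$. If $E\ge4$, then $\omega\le3-E\le-E/4$. Otherwise $\kappa$ is a subdivergence, and on $D_*$ it is a component only for a range of $\log h$ of length at most $\log32$. At most $3n$ different components occur as $h$ varies. Hence
$$\log W\big|_{\varepsilon=0}\le Cn-\frac14\int_0^1\sum_\kappa E(\kappa)\,\frac{dh}h .$$

Let $q_v$ be the smallest scale at the vertex $v$ divided by the largest. When $h$ lies between these two scales, $v$ contributes at least $1$ to $\sum E(\kappa)$. So $W|_{\varepsilon=0}\le C^n\prod q_v^{1/4}$. Walking along the circle from $e_0$ shows that every scale is at least $\prod q_v$. The photon factors $\ell_e^{2\operatorname{Re}\varepsilon}$ therefore cost at most $\prod q_v^{-1/8}$, and
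$$W\le C^n\prod_vq_v^{1/8}.$$

Write $\langle e,e'\rangle=\min(\ell_e/\ell_{e'},\ell_{e'}/\ell_e)$. If $e_-,e_+$ are the fermion lines entering and leaving $v$, and $p$ is its chord, then $q_v^{1/8}\le\langle p,e_-\rangle^{1/16}\langle e_+,e_-\rangle^{1/16}$. Integrate the short photon scales first, using one factor for each. Then integrate the short fermion scales, backwards along the circle. Each integral is at most $32$. ∎

### 3.4 The Contribution of One Forest

**Proposition 3.7.** *The integral $I(G,\mathfrak F)$ converges absolutely for $\frac12<\operatorname{Re}\varepsilon<1$. It continues meromorphically to $-1/(16n)<\operatorname{Re}\varepsilon<1$, and*
$$|I(G,\mathfrak F)|\le C^n|\varepsilon|^{-k(\mathfrak F)}\qquad\text{for }0<|\varepsilon|<1/(16n).$$

*Proof.* **Step 1: Adapted positions.** Let $x_\beta$ be the position of the first vertex of $\beta$. By translation invariance we may take $x_G=0$. For each block $\beta$ of $\gamma\in\mathfrak F\cup\{G\}$, put $x_\beta-x_\gamma=\ell(\gamma)Y_\beta$. Then

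$$x_v=\sum_{\gamma\ni v}\ell(\gamma)\,Y_{\beta(\gamma,v)},\tag{3.7}$$

where $\beta(\gamma,v)$ is the block of $\gamma$ containing $v$. We integrate over the $Y_\beta$ of all blocks other than first blocks.

The Jacobian and the powers of $\ell_e$ in (3.4) multiply to $\mathcal J(\hat\ell)\prod t_\gamma^{z_\gamma}$, where
$$z_\gamma=-\omega_\gamma+2n_\gamma\varepsilon .$$
Hence
$$I(G,\mathfrak F)=\int_{\Omega_{\mathfrak F}}d\hat\ell\int\prod_\gamma t_\gamma^{z_\gamma-1}dt_\gamma\;\Psi(t),\qquad\Psi(t)=\mathcal J(\hat\ell)\int dY\,e^{i\tau^2\Phi}\prod_ek_e(y_e).$$
Likewise $W=\hat W(\hat\ell)\prod t_\gamma^{\operatorname{Re}z_\gamma}$, because a minimizing tree spans each member of $\mathfrak F$.

Consider an endpoint $v$ of a line $e$. The members of $\mathfrak F$ that contain $v$ but not $e$ form a chain $\gamma_1\supset\gamma_2\supset\cdots$, and $e$ is a leg of each of them. By (3.7), $y_e$ is a term independent of $t$ plus, for each endpoint, a sum

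$$\pm\sum_k\lambda_k\,t_{\gamma_1}\cdots t_{\gamma_k}\,Y_{\beta(\gamma_k,v)},\tag{3.8}$$

where the numbers $0<\lambda_k\le1$ depend only on $\hat\ell$. In particular, all $\ell_e$, $y_e$ and $x_v$ are polynomials in $t$.

**Step 2: Complex values of $t$.** For a fermion line $e$ of $\gamma\in\mathfrak F$, let $d(e,\gamma)$ be the number of smaller members of $\mathfrak F$ that contain $e$. Summing over the fermion lines of $\gamma$, put
$$s_\gamma=\sum_e2^{-d(e,\gamma)}\ge1,\qquad R_\gamma=\sum_e2^{-d(e,\gamma)}|y_e| .$$
Geometric series and the Cauchy–Schwarz inequality give

$$\sum_\gamma s_\gamma\le4n,\qquad\sum_\gamma R_\gamma^2/s_\gamma\le2Q.\tag{3.9}$$

For real $t$, following the fermion lines through $\gamma$ shows that $|Y_\beta|\le R_\gamma$ for every block $\beta$ of $\gamma$.

**Claim 1:** *For a small constant $c_2$, the function $\Psi$ is holomorphic and bounded by $C^n\hat W$ on the set of $t'$ such that $|t'_\gamma-t_\gamma|<c_2/s_\gamma$ for all $\gamma$ and some $t\in(0,\delta)^{\mathfrak F}$.*

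Primes will denote values at $t'$. Take a chain $\gamma_1\supset\dots\supset\gamma_k=\gamma$ in which each member is the parent of the next. Then $s_{\gamma_j}\ge2^{j-k}s_\gamma$, and all coordinates of $t$ and $t'$ have modulus at most $1/8$. Therefore

$$|t'_{\gamma_1}\cdots t'_{\gamma_k}-t_{\gamma_1}\cdots t_{\gamma_k}|\le8c_2\,4^{-k}/s_\gamma .\tag{3.10}$$

In particular $|\ell_e'-\ell_e|\le2c_2$. Each $\gamma$ has at most three legs, so (3.8), (3.9) and (3.10) give

$$\sum_e|y_e'-y_e|^2\le Cc_2^2\sum_\gamma R_\gamma^2/s_\gamma^2\le Cc_2^2Q.\tag{3.11}$$

Next we treat the phase. Let $d_\gamma$ be the number of members of $\mathfrak F$ containing $\gamma$, including $\gamma$ itself. By (3.7) and (3.10),
$$|x_v'-x_v|\le8c_2\sum_{\gamma\ni v}4^{-d_\gamma}R_\gamma/s_\gamma .$$
Since $\Phi$ is quadratic,
$$|\Phi'-\Phi|\le\sum_v|x_v'-x_v|\sum_{\text{fermion }e\ni v}(|\xi_e|+|\xi_e'|).$$
For $e$ in $\gamma$ we have $|\ell_e|,|\ell'_e|\le2^{-d(e,\gamma)}$. Consequently

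$$|\Phi'-\Phi|\le Cc_2\sum_\gamma4^{-d_\gamma}\frac{R_\gamma}{s_\gamma}\Big(R_\gamma+R_\gamma'+\sum_{\text{fermion legs }e}(|y_e|+|y_e'|)\Big)\le Cc_2Q.\tag{3.12}$$

The last inequality uses Cauchy–Schwarz, (3.9) and (3.11). It also uses that a line is a leg of at most two members with a given value of $d_\gamma$.

Now take $c_1$ and $c_2$ small. By (3.5), (3.6), (3.11) and (3.12), the integrand at $t'$ is at most
$$C^n\exp\Big(-\frac{c_0}2\sum_{e\in T}|y_e|^2\Big),$$
where $y_e$ is evaluated at the real point $t$ and $T$ is a minimizing tree. Integrating in the variables $(y_e)_{e\in T}$ gives $|\Psi(t')|\le C^n\hat W$. The same majorant gives holomorphy. This proves Claim 1.

**Step 3: Members that own no chord.**

**Claim 2:** *If $\gamma\in\mathfrak F$ owns no chord, then $\Psi$ and $\partial\Psi/\partial t_\gamma$ vanish at $t_\gamma=0$.*

By analyticity we may take the other coordinates of $t$ to be positive. The member $\gamma$ has at least two blocks, no chord joins two of them, and at most one chord leaves $\gamma$. So it has a block $\beta$ from which no chord leaves. This block has an odd number of fermion lines. Choose also a fermion line $e_1$ owned by $\gamma$.

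As integration variables inside $\gamma$ we use the $y_e$ of its fermion lines. This linear change does not depend on $t_\gamma$. Consider two reflections: one changes the sign of $y_{e_1}$, and the other changes the signs of all $y_e$ in $\beta$. Both preserve the photon kernels of $\gamma$, and these kernels do not depend on $t_\gamma$.

The phase and the lines outside $\gamma$ depend on the inner variables only through $t_\gamma y_e$. Since $k(0;y)$ is odd, the integrand at $t_\gamma=0$ is odd under each reflection. Its derivative at $t_\gamma=0$ is a sum of terms, each of which alters the dependence on only one variable $y_e$. Such a term is still odd under a reflection that does not move $y_e$. All these integrals vanish, which proves Claim 2.

**Step 4: The integrals over $t$.** Let $g=g_0+g_1t+\cdots$ be holomorphic and bounded by $M$ within distance $c_2/s_\gamma$ of $(0,\delta)$. The identity
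$$\int_0^\delta t^{z-1}g\,dt=\int_0^\delta t^{z-1}(g-g_0-g_1t)\,dt+\frac{g_0\delta^z}z+\frac{g_1\delta^{z+1}}{z+1}$$
continues the left side to $\operatorname{Re}z>-2$. Take $z=z_\gamma$ and $|\varepsilon|<1/(16n)$. By Cauchy's estimates the result is at most $CMs_\gamma^2/|\varepsilon|$. If $g_0=g_1=0$, it is at most $CMs_\gamma^2$.

Apply this to each variable in turn. By (3.9), $\prod s_\gamma\le e^{4n}$. The two claims then bound the continued integral over $t$ by $C^n|\varepsilon|^{-k(\mathfrak F)}\hat W$.

Finally, $\Omega_{\mathfrak F}\times(\delta/2,\delta)^{\mathfrak F}$ is contained in $D_*$. By Lemma 3.6, $\hat W$ is integrable on $\Omega_{\mathfrak F}$, locally uniformly in the strip, and its integral is at most $C^n$ for $|\varepsilon|<1/(16n)$. This gives the continuation and the bound. For $\operatorname{Re}\varepsilon>\frac12$ all $\operatorname{Re}z_\gamma$ are positive, so the same majorants give absolute convergence. ∎

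### 3.5 Summing over the Diagrams

*Proof of Theorem 3.1.* For $\operatorname{Re}\varepsilon\ge1$ the photon factors are polynomially bounded. One fermion kernel is bounded, and the others are integrable with Gaussian decay. So $L_{\rm long}$ and $H(\tau)$ converge absolutely there. With Proposition 3.7, they are holomorphic for $\operatorname{Re}\varepsilon>\frac12$ and meromorphic for $\operatorname{Re}\varepsilon>-1/(16n)$.

For $0<|\varepsilon|<1/(16n)$, Lemma 3.5 and Proposition 3.7 give
$$|\varepsilon^nL_{\rm long}|+|\varepsilon^nH(\tau)|\le C^n\sum_{k=0}^n(n|\varepsilon|)^{n-k}\le C^n .$$
In particular, both products are holomorphic at $\varepsilon=0$.

Write $H(\tau)=\sum H_j\tau^j$ for $|\tau|<2\varrho$. The integral in (3.3) continues as
$$\int_\varrho^1\tau^{2n\varepsilon-5}H(\tau)\,d\tau+\sum_{j\ge0}\frac{H_j\,\varrho^{2n\varepsilon-4+j}}{2n\varepsilon-4+j}.$$
Put $p_n^\varepsilon=H_4/(2n\varepsilon)$. Subtracting it removes the only new pole in the disc, and the remaining terms cost only a fixed power of $n$. Thus $|K_n^\varepsilon|\le C^n$.

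In the original coordinates, (2.1) shows that the integrand of $H$ depends on the parameters only through $\tau m$, $\tau^2a$ and $\tau^2b$. It is analytic at zero in these quantities. So $H_4$ is a linear combination of the monomials $m^ia^jb^k$ with $i+2j+2k=4$, as required.

The Landau poles enter only through the scalar factor in (3.2). For fixed $r$, a term with $j$ long fermion lines therefore has poles of order at most $j\le2n$.

It remains to reach all $(w,r)$. Choose $\zeta$ so that $\log a-\zeta$ and $\log b-\zeta$ both have imaginary part in $(-\frac\pi2,\frac\pi2)$, and use (2.3) as a definition. The admissible $\zeta$ form a connected set, so the result does not depend on the choice. The polynomial $p_n^\varepsilon$ obeys (2.3) with $e^{2\zeta}$ in place of $e^{(2-n\varepsilon)\zeta}$. The discrepancy is $H_4(e^{-n\varepsilon\zeta}-1)/(2n\varepsilon)$, and after multiplication by $\varepsilon^n$ it is again holomorphic and at most $C^n$. ∎

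## 4 Renormalization

Fix $m>0$. For a function $g$ of the field, let
$$\Lambda g=\partial_f^3\,g(f,f)\big|_{f=f_*}.$$
This functional annihilates $\mathcal P$. Since $\partial_mL_0$ has poles, it is not a polynomial in $f$, and we can choose $f_*>0$ with $\Lambda\partial_mL_0(m)\ne0$. Write
$$\mathbb L^\varepsilon(m_0)=L_0(m_0)+\sum_{n\ge1}\alpha^n(L_n^\varepsilon-p_n^\varepsilon)(m_0).$$

**Definition 4.1 (Reference Scheme).** For $m'$ near $m$, the *bare mass* is the unique formal series $m_0=m'+\mathcal O(\alpha)$ with $\Lambda\mathbb L^\varepsilon(m_0)=\Lambda L_0(m')$. Let $R_n^\varepsilon(m')=[\alpha^n]\,\mathbb L^\varepsilon(m_0)$. We define $L_n(m')$ to be the constant term of $R_n^\varepsilon(m')$ at $\varepsilon=0$.

**Definition 4.2 (Renormalization Schemes).** A *scheme* consists of real formal series $\tilde\alpha=\alpha+\mathcal O(\alpha^2)$ and $\tilde m=m+\mathcal O(\alpha)$, independent of the field, together with polynomials $q_n\in\mathcal P$. Its Lagrangian is

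$$\sum_{n\ge0}\mathcal L_n\alpha^n=\sum_{n\ge0}\tilde\alpha^nL_n(\tilde m)+\sum_{n\ge1}q_n\alpha^n.\tag{4.1}$$

We make no assumption on the growth of $\tilde\alpha$, $\tilde m$ or $q_n$.

To compare this with the customary definition, recall what renormalizability says for quenched QED; see [11, 23], and [5, 18] for external fields. There is a series $Z(\alpha,\varepsilon)=1+\mathcal O(\alpha)$, independent of the mass and the field, such that every coefficient of $\mathbb L^\varepsilon(Zm)$ is regular at $\varepsilon=0$ modulo $\mathcal P$. The renormalized Lagrangian is the limit $\varepsilon\to0$. This fact serves only to identify our series with the usual one, and no estimate depends on it.

**Proposition 4.3.** *For any such $Z$, the limit is $\sum_n\alpha^nL_n(\tilde m)$ modulo $\mathcal P$, for some series $\tilde m=m+\mathcal O(\alpha)$.*

*Proof.* Define $\tilde m^\varepsilon=m+\mathcal O(\alpha)$ by $\Lambda L_0(\tilde m^\varepsilon)=\Lambda\mathbb L^\varepsilon(Zm)$. Its coefficients are regular at $\varepsilon=0$. By uniqueness, $Zm$ is the bare mass for $m'=\tilde m^\varepsilon$, so $\mathbb L^\varepsilon(Zm)=\sum\alpha^nR_n^\varepsilon(\tilde m^\varepsilon)$. This holds for all masses near $m$. By induction on $n$, each $R_n^\varepsilon$ is regular modulo $\mathcal P$. Now put $\varepsilon=0$. ∎

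The amplitudes are real for real parameters, because $S^\dagger=\gamma_5S\gamma_5$. So $\tilde m$ is real when $Z$ is. The on-shell scheme is a further finite change of the mass, followed by subtraction of the terms of order at most two in the field. It is therefore of the form (4.1).

**Proposition 4.4.** *For $n\ge1$ and $m'$ near $m$, the function $L_n$ is holomorphic in $(m',w,r)$ away from the Landau poles, and $|L_n|\le C^nn!$ locally uniformly.*

*Proof.* Fix $n$, let $|\varepsilon|<1/(16n)$, and put $x=\alpha/\varepsilon$. Up to order $n$, the series $\mathbb L^\varepsilon(m_0)-L_0(m')$ agrees with
$$\mathcal K(x,m_0)=L_0(m_0)-L_0(m')+\sum_{k=1}^nx^kK_k^\varepsilon(m_0).$$
By Theorem 3.1, $\mathcal K$ is holomorphic and bounded on a fixed neighbourhood of $(0,m')$, uniformly in $n$ and $\varepsilon$.

The implicit function theorem solves $\Lambda\mathcal K=0$ on a fixed disc $|x|<c$, with $|m_0-m'|\le C|x|$. Substitute this solution into $\mathcal K$ and take the coefficient of $x^n$. It follows that $\varepsilon^nR_n^\varepsilon$ is holomorphic in $\varepsilon$ and at most $C^n$. Averaging $R_n^\varepsilon$ over the circle $|\varepsilon|=1/(32n)$ gives $|L_n|\le(32Cn)^n$. ∎

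## 5 Connection with the Zero-Dimensional Theory

In zero dimensions the photon is a standard Gaussian variable $X$, and as a formal series
$$\mathbb E\log(m+i\sqrt\alpha\,X)=\log m+\sum_{n\ge1}\frac{(-1)^{n+1}}{2n}\,\frac{(2n-1)!!}{m^{2n}}\,\alpha^n .$$
The number of chord diagrams appears as the coefficient of a pole of order $2n$. We now show that the four-dimensional coefficients have a pole of the same kind. Define

$$\mu_n^\varepsilon(r)=\lim_{m\to-i\sqrt{2r}}(m^2+2r)^{2n}L_n^\varepsilon(m;1,r).\tag{5.1}$$

**Theorem 5.1.** *For $r>0$, the function $\mu_n^\varepsilon(r)$ is regular at $\varepsilon=0$. Its value $\mu_n(r)$ satisfies $-\mu_n(r)\ge c^n(2n-1)!!$ for all $n\ge1$.*

*Proof.* Let $\rho=\sqrt{2r}$, and let $\Pi$ be the spectral projection of $\mathcal D$ for the eigenvalue $\rho$. It is nonzero, since $\rho^2$ is an eigenvalue of $\mathcal D^2$ and $\gamma_5$ anticommutes with $\mathcal D$. By (2.1), its kernel is a phase times a polynomial times a Gaussian in $x-y$.

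**Step 1: The leading pole.** Only the term in which all $2n$ fermion lines are long contributes to (5.1). In that term the fermion kernels are bounded by Gaussians. Each vertex lies on one chord, so integrating $x_{2n},\dots,x_2$ in turn shows absolute convergence for $\operatorname{Re}\varepsilon>-1$. This gives regularity at $\varepsilon=0$.

The long part of $S$ has residue $\Pi$ at $m=-i\rho$. Hence

$$\mu_n(r)=-\frac{(8r)^n}{2n}M_n,\qquad M_n=\sum_G\int\operatorname{tr}\big[\gamma_{\mu_1}\Pi(x_1,x_2)\cdots\gamma_{\mu_{2n}}\Pi(x_{2n},x_1)\big]\prod_{\{i,j\}\in G}\frac{\delta_{\mu_i\mu_j}}{\pi|x_i-x_j|^2}\,dx.\tag{5.2}$$

**Step 2: Positivity.** In the photon propagator at $\varepsilon=0$, keep only the scales $\eta<\ell<1/\eta$. The result is the covariance of a smooth, stationary, real Gaussian field $A_\mu$. It increases pointwise to the full propagator as $\eta\to0$. Let $M_{n,\eta}$ be the corresponding sum (5.2).

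Let $\chi$ be the indicator function of a cube of volume $V$. The operator $X=\Pi\,\chi\gamma_\mu A_\mu\,\Pi$ is self-adjoint and Hilbert–Schmidt. By Wick's theorem and dominated convergence,
$$M_{n,\eta}=\lim_{V\to\infty}V^{-1}\,\mathbb E\operatorname{Tr}X^{2n}.$$

Choose a normalized Schwartz function $\varphi$ in the range of $\Pi$. Its magnetic translates $\varphi_z$ are equal to $\varphi(x-z)$ times a scalar phase, and they also lie in the range of $\Pi$. We have $\int|\langle\varphi_z,\varphi_{z'}\rangle|\,dz'\le\|\varphi\|_1^2$. Schur's test therefore gives $\int|\varphi_z\rangle\langle\varphi_z|\,dz\le\|\varphi\|_1^2$. With Jensen's inequality for the spectral measures of $X$, we get
$$\|\varphi\|_1^2\operatorname{Tr}X^{2n}\ge\int\langle\varphi_z,X^{2n}\varphi_z\rangle\,dz\ge\int\langle\varphi_z,X\varphi_z\rangle^{2n}\,dz .$$

Put $j_\mu=\varphi^\dagger\gamma_\mu\varphi$. Then $\langle\varphi_z,X\varphi_z\rangle=\int\chi(x)A_\mu(x)j_\mu(x-z)\,dx$ is a centred real Gaussian variable. Its moment of order $2n$ is $(2n-1)!!$ times the $n$-th power of its variance. Take expectations, let $V\to\infty$, and then let $\eta\to0$. This gives
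$$M_n\ge\|\varphi\|_1^{-2}\,(2n-1)!!\;\mathcal E^n,\qquad\mathcal E=\iint\frac{j_\mu(x)j_\mu(y)}{\pi|x-y|^2}\,dx\,dy .$$

**Step 3: The current is not zero.** The Fourier transform of $|x|^{-2}$ is positive, so $\mathcal E>0$ unless $j=0$. With $F_{\mu\nu}=\partial_\mu\mathsf B_\nu-\partial_\nu\mathsf B_\mu$ we have
$$[\mathcal D,x_\nu\pi_\nu]=-i\mathcal D-iF_{\mu\nu}\gamma_\mu x_\nu .$$
The left side has expectation zero in the eigenfunction $\varphi$. Thus $\int F_{\mu\nu}j_\mu x_\nu\,dx=-\rho\ne0$, and so $j\ne0$. ∎

**Example 5.2.** We can check (5.2) against the known two-loop result. For $r=1$ a direct calculation gives
$$\operatorname{tr}[\gamma_\mu\Pi(0,x)\gamma_\mu\Pi(x,0)]=\frac2{(2\pi)^4}\Big(2-\frac{|x|^2}2\Big)e^{-|x|^2/2}.$$
Hence $M_1=1/(4\pi^3)$ and $\mu_1(1)=-1/\pi^3$. By (2.3), the leading pole is $-f^4/(\pi^3(m^2+2f)^2)$. The coefficient of $\alpha$ found in [8] is
$$-\frac{2m^4}{(4\pi)^3\kappa^2}\big(3\xi(\kappa)^2-\xi'(\kappa)\big),\qquad\xi(\kappa)=-\kappa\Big(\psi(\kappa)-\log\kappa+\frac1{2\kappa}\Big),\quad\kappa=\frac{m^2}{2f}.$$
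Its double pole at $\kappa=-1$ is exactly the same.

**Corollary 5.3.** *The function $\mu_n^\varepsilon(r)$ is regular at $\varepsilon=0$ for every $r\in\mathbb C\setminus(-\infty,0]$. For all $r$ outside a polar set, $\mu_1(r)\ne0$ and $(\mu_n(r))$ diverges factorially.*

*Proof.* Let $U$ be the slit plane with the positive integers removed. For $r\in U$, the equation $j+rk=r$ has only the solution $(j,k)=(0,1)$. Apply Cauchy's formula in $m$ to Theorem 3.1. It shows that $\varepsilon^n\mu_n^\varepsilon(r)$ is holomorphic for $r\in U$ and $|\varepsilon|<1/(16n)$, and locally at most $C^n$.

The coefficients of negative powers of $\varepsilon$ in $\mu_n^\varepsilon$ vanish for $0<r<1$ by Theorem 5.1. Hence they vanish on $U$. Also $|\mu_n|\le C^nn!$ locally on $U$. Now apply Lemma A.1 with the point $r=\frac12$, and discard the countably many zeros of $\mu_1$. ∎

## 6 Asymptotics of the Lagrangian

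Fix $r$. Let $\mathcal S$ be the closed discrete set of $w$ for which $(m,w,r)$ is a Landau pole. Choose $w_0\in\mathcal S$ with $me^{-w_0/2}=-i\sqrt{2r}$, and put
$$u=m'^2+2re^w .$$

**Lemma 6.1.** *For $n\ge1$, the function $u^{2n}L_n$ is holomorphic near $(m',w)=(m,w_0)$, and its value there is $c_n=e^{(2n+2)w_0}\mu_n(r)$. In every scheme, with $m'=m$, the function $u^{2n}\mathcal L_n$ is holomorphic at $w_0$ and has the same value.*

*Proof.* The coefficient $R_n^\varepsilon$ is $L_n^\varepsilon-p_n^\varepsilon$ plus a linear combination of $j$-th mass derivatives of the terms of order $k<n$, where $j+k\le n$. Such a derivative has a pole of order at most $2k+j<2n$. So only $L_n^\varepsilon$ contributes to the leading pole. Its contribution is given by (2.3) and (5.1), and it is regular at $\varepsilon=0$ by Corollary 5.3. The same count of pole orders applies to the substitution (4.1). ∎

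**Proposition 6.2.** *Suppose that $\mu_1(r)\ne0$ and that $(\mu_n(r))$ diverges factorially. Then, in every scheme, $(\mathcal L_n(w))$ diverges factorially for all $w$ outside a polar set.*

*Proof.* Since $r$ is fixed, we may write $\sum q_n\alpha^n=q^{(0)}+q^{(1)}e^w+q^{(2)}e^{2w}$, where the $q^{(i)}$ are series in $\alpha$. The scheme is then given by five series,
$$\tilde\alpha,\quad\tilde m-m,\quad q^{(0)},\quad q^{(1)},\quad q^{(2)}.$$

**Case 1: All five series are Gevrey** in the sense of Appendix A. By Proposition 4.4 and Lemma A.2, $|\mathcal L_n|\le C^nn!$ locally uniformly on $\mathbb C\setminus\mathcal S$. The functions $u^{2n}\mathcal L_n$ are holomorphic on the domain $(\mathbb C\setminus\mathcal S)\cup\{w_0\}$. By the maximum principle they obey a bound of the same form there. Their values $c_n$ at $w_0$ diverge factorially. Lemma A.1 gives the result.

**Case 2: One of the five series is not Gevrey.** Suppose that the set $X$ where $(\mathcal L_n(w))$ does not diverge factorially is not polar. Then $X$ is uncountable, so it has an accumulation point in $\mathbb C\setminus\mathcal S$.

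The five functions $L_1$, $\partial_mL_0$, $1$, $e^w$, $e^{2w}$ are linearly independent, because the first has a double pole at $w_0$ and the second has a simple pole. By analyticity they remain independent on $X$. So there are points $w_1,\dots,w_5\in X$ at which their values form an invertible matrix.

Evaluate the right side of (4.1) at these points and omit the constant terms. This defines a formal map $\mathbb C^5\to\mathbb C^5$ of the five variables above. It is Gevrey by Proposition 4.4, and its linear part is invertible. It sends the five series of the scheme to the series $\sum_{n\ge1}\mathcal L_n(w_i)\alpha^n$, and these are Gevrey because $w_i\in X$. By Lemma A.2, the five series of the scheme are Gevrey. This is a contradiction. ∎

*Proof of Theorem 1.1.* (1) For $r>0$, Theorem 5.1 supplies the hypotheses of Proposition 6.2. A polar set has Hausdorff dimension zero.

(2) Take an imaginary $r$ outside the polar set of Corollary 5.3. Put
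$$L_n^*(m',w)=\overline{L_n(\overline{m'},\bar w)},\qquad L_n^\pm=L_n\pm L_n^* .$$
The series $\tilde\alpha$ and $\tilde m$ are real. So for real $w$, using $L_n^\pm$ and the corresponding polynomials in (4.1) produces $2\operatorname{Re}\mathcal L_n$ and $2i\operatorname{Im}\mathcal L_n$.

The equation $r=j+\bar rk$ has no solution with $j,k\ge0$. Hence $L_n^*$ and $\partial_mL_0^*$ are regular at $(m,w_0)$. The functions $L_n^\pm$ therefore have the same leading poles at $w_0$ as $L_n$. They also obey the bound of Proposition 4.4 outside $\mathcal S\cup\bar{\mathcal S}$. These are the only properties used in the proof of Proposition 6.2, so that proof applies to both signs.

Thus the real and imaginary parts diverge factorially for almost every $f>0$. This holds for almost every imaginary $r$. By Fubini's theorem, the exceptional pairs of field invariants form a null set, and so do the exceptional fields $(\mathbf E,\mathbf B)$.

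(3) The upper bound is Proposition 4.4. For $r>0$, Theorem 5.1 gives $|c_n|\ge c^nn!$ for every $n$. Apply the second part of Lemma A.1 to $u^{2n}L_n$. On the segment corresponding to $I$, the function $\log|u|$ is bounded and $df$ is comparable with $dw$. ∎

## 7 Conclusions and Further Questions

### 7.1 Results

At a Landau pole, the sum of all quenched diagrams becomes an even moment of a self-adjoint random operator. This moment is at least an exponential factor times the number of chord diagrams (Theorem 5.1). The upper bound of Theorem 3.1 then forces factorial growth at almost every field strength, and no change of scheme removes it (Proposition 6.2). In the reference scheme, the Borel transform in $\alpha$ has a finite, nonzero radius of convergence for almost every field.

### 7.2 Questions and Discussion

1. Is the exceptional set of fields empty? Our method does not decide any single field. It also does not reach fields with $\mathbf E\cdot\mathbf B=0$, where the Landau poles merge into cuts.
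2. Does each $N$-photon amplitude diverge, and does the quenched beta function? Our lower bound is not uniform as the field tends to zero. For the same reason it does not conflict with the factor $e^{\alpha\pi}$ of [1, 17], where the weak-field limit is taken order by order.
3. Is the radius of convergence of the Borel transform given by a complex Maxwell–Dirac solution, as [2, 15] suggest?

## Appendix A. Analytic Tools: Polar Sets and Gevrey Series

**Lemma A.1.** *Let $g_n$ be holomorphic on a domain $U\subset\mathbb C$, with $|g_n|\le C^nn!$ locally uniformly, and let $w_0\in U$.*

1. *If $(g_n(w_0))$ diverges factorially, then so does $(g_n(w))$ for all $w$ outside a polar set.*
2. *If $|g_n(w_0)|\ge c^nn!$ for all $n$, then $\int_I\big|\log(|g_n|/n!)\big|\,|dw|=\mathcal O(n)$ on every compact segment $I\subset U$.*

*Proof.* The functions $v_n=\frac1n\log(|g_n|/n!)$ are subharmonic and locally uniformly bounded above.

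(1) By the Brelot–Cartan theorem [21, §3.4], the upper semicontinuous regularization $v$ of $\limsup v_n$ is subharmonic, and it equals $\limsup v_n$ outside a polar set. Since $v(w_0)>-\infty$, the set $\{v=-\infty\}$ is also polar [21, §3.5].

(2) No subsequence of $(v_n)$ tends to $-\infty$ locally uniformly. Hence $(v_n)$ is bounded in $L^1_{\rm loc}$ [13, Theorem 4.1.9]. On each small disc, the Riesz decomposition therefore writes $v_n$ as a uniformly bounded harmonic function plus the logarithmic potential of a measure of bounded mass. The logarithm is integrable along segments, and the result follows. ∎

A formal map $F=\sum_{k\ge1}F_k$ between finite-dimensional spaces, with $F_k$ homogeneous of degree $k$, is called *Gevrey* if $|F_k|\le C^kk!$ on the unit ball. The next lemma is classical.

**Lemma A.2.** *A composition of Gevrey maps is Gevrey, with a constant depending only on those of the factors. The inverse of a Gevrey map with invertible linear part is Gevrey.*

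*Proof.* For $k\le N$ we have $k!\le N^{k-1}$. So if $F$ is Gevrey, the truncation of $NF(z/N)$ at degree $N$ is bounded on a fixed ball, uniformly in $N$. Conversely, suppose that for each $N$ some holomorphic map agrees with $NF(z/N)$ to degree $N$, and that these maps are uniformly bounded on a fixed ball. Then Cauchy's estimate gives $|F_N|\le C^NN^N$, so $F$ is Gevrey.

The rescaling $F\mapsto NF(z/N)$ commutes with composition and inversion, and it does not change the linear part. Uniform bounds on a fixed ball are preserved, on a smaller ball, by composition and by the holomorphic inverse function theorem. ∎
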